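\documentclass[10pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[hidelinks,breaklinks]{hyperref}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{lmodern}
\usepackage{sectsty}
\allsectionsfont{\sffamily\mdseries\upshape}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}

\let\phi\varphi
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Mat{Mat}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\Stab{Stab}
\DeclareMathOperator\diag{diag}
\renewcommand{\S}{\operatorname{S}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbb{F}}
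\newcommand{\Cinf}{\mathbb{C}_\infty}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fin}{\mathrm{fin}}

\title{\textsc{Purity for Drinfeld modular forms}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that the Ramanujan bound is an equality for Drinfeld newforms. If a cuspidal eigenform, of any rank and over any function field, is new at one prime, then its Hecke eigenvalues have exactly the predicted absolute value outside a finite set of primes which does not depend on the weight. In rank~2, we deduce that the proportion of eigensystems attaining the bound tends to~1 in the tower of principal congruence levels. The proof reduces cusp forms modulo the infinite place and applies a non-vanishing theorem for Hecke eigenvalues of automorphic functions in characteristic~$p$.
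\end{abstract}

\tableofcontents

\section{Introduction}

Deligne's proof of the Ramanujan conjecture \cite{Del69,Del74} rests on an equality: the two Frobenius eigenvalues attached to a cuspidal eigenform of weight $k\geq 2$ at a good prime~$p$ have absolute value exactly $p^{(k-1)/2}$. For Drinfeld cusp forms of rank~2, B\"ockle's Eichler--Shimura relation \cite{Boc02} shows that the Hecke eigenvalue $\alpha_\fp$ is itself a Frobenius eigenvalue. The analogue of Deligne's theorem in weight~$k$ and type~$l$ would therefore read
\begin{equation}\label{eq:intro}
|\alpha_\fp|_\infty=|\fp|^{\,l-k/2},
\end{equation}
where $|\fp|$ is the size of the residue field and the Hecke operators are normalised adelically. Let us call an eigenform \emph{pure} if \eqref{eq:intro} holds for all but finitely many~$\fp$.

Not every eigenform is pure. For instance, Li and Meemark \cite{LM08} found Hecke eigenvalues of three different absolute values in weight~6 and level $\Gamma_1(T)$. Work on the size of the eigenvalues has therefore concentrated on upper bounds. De Vries \cite{dV24a} proved the Ramanujan bound for the traces of the powers of~$\T_\fp$, and deduced the inequality $\leq$ in \eqref{eq:intro} when no eigenvalue is repeated $p$ times. For the group $\GL_2(\bF_q[T])$, he showed that the traces satisfy a strictly stronger bound \cite{dV24b,dV26}. In the other direction, he observed that the Ramanujan bound is attained by the $p^n$-th powers of a form of weight~2 and prime level \cite[\textsection 2]{dV26}. B\"ockle \cite{Boc15} has shown that eigensystems of rank~2 come from Hecke characters, but this does not determine the absolute values of the eigenvalues.

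In this paper, we show that purity holds for every eigenform which is new at some prime. In rank~2, we use the word \emph{new} in the sense of Bandini and Valentino \cite{BV19}: the form has level $\Gamma_0(\fq)$ locally at~$\fq$ and is killed by both trace maps. Definitions~\ref{def:harmonic} and~\ref{def:dmf} extend this to any rank~$r$, where there are Hecke operators $\T_{\fp,1},\dots,\T_{\fp,r}$ at each good prime.

\begin{theorem}[Theorem~\ref{thm:purity}]\label{thm:intro1}
Fix a global function field, a rank $r\geq2$, and a finite set $R$ of places containing~$\infty$. There is a finite set of places $\Sigma\supseteq R$ with the following property. Let $f$ be a cuspidal Drinfeld eigenform of rank~$r$, of any weight~$k$ and type~$l$, which is unramified outside~$R$ and new at some prime. Then its Hecke eigenvalues satisfy
\[
|\alpha_{\fp,i}|_\infty=|\fp|^{\,i(l-k/r)}\qquad\text{for all }\fp\notin\Sigma\text{ and }1\leq i\leq r.
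\]
\end{theorem}

In rank~2 over $\bF_q[T]$, with the Hecke operators of \cite{Gek88}, this says that the eigenvalue at~$\fp$ has degree exactly $k\deg(\fp)/2$. Exceptional primes cannot be avoided (Remark~\ref{rmk:exceptional}), but for each form their number is at most linear in the genus and in the degree of~$R$.

Bandini and Valentino showed that the Atkin operator at~$\fq$ has eigenvalues of exactly the Ramanujan size on newforms of level~$\fq$ \cite[Prop.~2.11]{BV19}. Our task is to carry this information from one prime to all the others. Traces are not suited to the purpose, since they only see multiplicities modulo~$p$. Instead, we normalise a cusp form by its supremum norm and reduce it modulo the maximal ideal of the valuation ring of~$\Cinf$. The result is an automorphic function with values in $\overline{\bF}_p$, whose Hecke eigenvalue at $\fp$ is non-zero precisely when the Ramanujan bound at $\fp$ is attained. Theorem~\ref{thm:intro1} then follows from a statement which does not involve Drinfeld modular forms.

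\begin{theorem}[Theorem~\ref{thm:nonvanishing}]\label{thm:intro2}
Let $\phi$ be an $\overline{\bF}_p$-valued automorphic Hecke eigenfunction on $\GL_r$ over the function field of a curve of genus $g_C$ over~$\bF_q$. Suppose that $\phi$ is unramified outside a finite set $R$ of places and harmonic at one place of~$R$. Then for each $i$, the eigenvalue of $\T_{w,i}$ vanishes for at most
\[
2r^3(p-1)\log_p(q)\,(g_C+\deg R)
\]
places $w\notin R$. These places lie in a finite set which does not depend on~$\phi$.
\end{theorem}

Our third result says that, although purity can fail, it holds for almost all cusp forms of rank~2. This includes levels at which the traces of all Hecke operators vanish \cite[\textsection 2]{dV26}.

\begin{theorem}[Corollary~\ref{cor:density}]\label{thm:intro3}
Let $r=2$, $k\geq2$ and $l\in\mathbb Z$, and let $\fn$ be a non-zero proper ideal. Among the cuspidal eigensystems of weight~$k$, type~$l$, and principal level~$\fn$, counted with algebraic multiplicity, the proportion which are not pure is at most
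\[
\frac32\prod_{\fq\mid\fn}\Big(1+\frac1{|\fq|}\Big)^{-1}.
\]
In particular, it tends to~0, uniformly in $k$ and~$l$, as $\fn$ runs through the ideals ordered by divisibility.
\end{theorem}

Theorem~\ref{thm:density} gives a version in every rank. We also show that in rank~2 and square-free level $\Gamma_0(\fn)$, every eigensystem which is not pure comes from level~1 (Corollary~\ref{cor:squarefree}). We do not determine the absolute values of the eigenvalues of the forms which are not pure.

Several ingredients have classical models. The use of the supremum norm is Hecke's, the bound on supports in \textsection\ref{sec:supports} adapts arguments of Harder \cite{Har74} and Teitelbaum \cite{Tei91}, and Lemma~\ref{lem:CW} is the argument behind the Chevalley--Warning theorem. Theorem~\ref{thm:intro2} may be viewed as an automorphic counterpart of the fact that a family of curves with a totally degenerate fibre is generically ordinary.

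\subsection*{Outline of the paper}
Section~\ref{sec:automorphic} introduces harmonic automorphic functions and bounds their supports. Section~\ref{sec:nonvanishing} contains the proof of Theorem~\ref{thm:intro2}. In Section~\ref{sec:dmf}, we construct the reduction of a Drinfeld cusp form at~$\infty$ and prove Theorems~\ref{thm:intro1} and~\ref{thm:intro3}.

\subsection*{Notation and conventions}
Let $q$ be a power of a prime~$p$, and let $K$ be the function field of a smooth, projective, geometrically connected curve $C/\bF_q$ of genus~$g_C$. For a place $w$, we write $K_w$, $\cO_w$, $\varpi_w$ and $\bF_w$ for the completion, its valuation ring, a uniformiser and the residue field, and we put $|w|=\#\bF_w=q^{\deg w}$. A finite set of places is identified with the corresponding reduced divisor. The ring of adeles is~$\bA$, and the degree of an idele $x$ is $\deg x=\sum_w \operatorname{ord}_w(x_w)\deg w$.

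We fix a place $\infty$ and let $A\subset K$ be the ring of functions regular away from it. The other places are called primes and are denoted by $\fp$ or~$\fq$. We write $\bA_\fin$ for the finite adeles and $\hat A=\prod_\fp\cO_\fp$. The field $\Cinf$ is a completed algebraic closure of $K_\infty$, with absolute value $|\cdot|=|\cdot|_\infty$ normalised by $|\varpi_\infty|=q^{-\deg\infty}$. Its residue field $\bF$ is an algebraic closure of~$\bF_p$.

Throughout, $r\geq2$ and $G=\GL_r$. We denote by $G_w(n)$ the kernel of $G(\cO_w)\to G(\cO_w/\varpi_w^n)$.

\section{Automorphic functions in characteristic \texorpdfstring{$p$}{p}}\label{sec:automorphic}

This section collects two local identities, one at unramified places and one at a harmonic place, and then shows that harmonic automorphic functions have bounded support. The place~$\infty$ has no special role until Section~\ref{sec:dmf}.

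\subsection{Hecke operators}

A representation of $G(\bA)$ or $G(\bA_\fin)$ is \emph{smooth} if every vector has an open stabiliser. Our first example is the space $\cA$ of those functions
\[
\phi\colon G(K)\backslash G(\bA)\longrightarrow\bF
\]
which are right invariant under some open subgroup, with the action $(h\phi)(g)=\phi(gh)$.

For a place $w$ and $1\leq i\leq r$, let $t_{w,i}=\diag(1,\dots,1,\varpi_w^{-1},\dots,\varpi_w^{-1})\in G(K_w)$, with $i$ entries equal to $\varpi_w^{-1}$. If $\phi$ is a $G(\cO_w)$-fixed vector in a smooth representation, we put
\[
\T_{w,i}\,\phi=\sum_{h\in G(\cO_w)t_{w,i}G(\cO_w)/G(\cO_w)}h\phi .
\]
These operators commute with each other. The operator $\T_{w,r}$ is the action of a central element and is therefore invertible.

\begin{definition}
Let $R$ be a finite set of places. A vector $\phi$ is \emph{unramified outside~$R$} if it is fixed by $G(\cO_w)$ for all $w\notin R$. Such a vector is an \emph{eigenvector} if $\phi\neq0$ and $\T_{w,i}\phi=\lambda_{w,i}\phi$ for all $w\notin R$ and all~$i$. The family of scalars $(\lambda_{w,i})$ is its \emph{eigensystem}.
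\end{definition}

Given $1\leq i\leq r-1$, we write $P\subset G$ for the stabiliser of the span of the first $r-i$ standard basis vectors, and $\Mat$ for the additive group of $(r-i)\times i$ matrices. The unipotent radical of $P$ consists of the matrices
\[
n(x)=\begin{pmatrix}1_{r-i}&x\\0&1_i\end{pmatrix},\qquad x\in\Mat,
\]
and $t_{w,i}\,n(x)\,t_{w,i}^{-1}=n(\varpi_wx)$. The next lemma is a computation of the kind that underlies the mod~$p$ Satake isomorphism \cite{Her11}.

\begin{lemma}\label{lem:unramified}
Let $1\leq i\leq r-1$. If $\phi\in\cA$ is fixed by $G(\cO_w)$ and $\T_{w,i}\phi=0$, then
\[
\sum_{x\in\varpi_w^{-2}\Mat(\cO_w)/\Mat(\cO_w)}n(x)\phi=0.
\]
\end{lemma}

\begin{proof}
We drop the subscripts and put $N_j=n(\varpi^j\Mat(\cO))$. For a lattice $L=h\cO^r$, write $\phi_L=h\phi$. Then $\T\phi=\sum\phi_L$, where $L$ runs over the lattices with $\cO^r\subset L\subset\varpi^{-1}\cO^r$ and $\dim L/\cO^r=i$. Split this sum into $N_0$-orbits and apply the operator $\sum_{n\in N_{-1}/N_0}n$. The orbit of $L$ contributes
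\begin{equation}\label{eq:orbit}
\sum_{n\in N_{-1}/(N_0\cap\Stab L)}\phi_{nL}.
\end{equation}
If $L$ is stabilised by an element of $N_{-1}\setminus N_0$, then the number of times each term of \eqref{eq:orbit} is repeated is divisible by~$p$, and \eqref{eq:orbit} vanishes.

Let $\operatorname{pr}$ be the projection to the last $i$ coordinates. Suppose that $\operatorname{pr}\colon L/\cO^r\to\varpi^{-1}\cO^i/\cO^i$ is not bijective, so that it is neither injective nor surjective. Then there are a primitive column vector $e\in\cO^{r-i}$ with $(\varpi^{-1}e,0)\in L$ and a primitive row vector $\lambda\in\cO^i$ with $\lambda\operatorname{pr}(L)\subseteq\cO$. The element $n(\varpi^{-1}e\lambda)\in N_{-1}\setminus N_0$ stabilises~$L$, so the orbit of $L$ contributes nothing.

The remaining lattices form the orbit of $t\cO^r$, whose stabiliser in $N_0$ is~$N_1$. Hence
\[
0=\sum_{n\in N_{-1}/N_0}n\T\phi=\sum_{n\in N_{-1}/N_1}nt\phi=t\sum_{n\in N_{-2}/N_0}n\phi.\qedhere
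\]
\end{proof}

\subsection{Harmonic vectors}

Let $v$ be a place. Denote by $\tilde I_v\subset G(\cO_v)$ the Iwahori subgroup of matrices which are upper triangular modulo~$\varpi_v$, and put $I_v=\tilde I_v\cap\SL_r(K_v)$. Let $s_0,\dots,s_{r-1}$ be the simple reflections in the affine Weyl group of $\SL_r(K_v)$, and let $Q_{v,j}=I_v\sqcup I_vs_jI_v$ be the corresponding parahoric subgroups. Each of them contains $I_v$ with index $|v|+1$.

\begin{definition}\label{def:harmonic}
A vector $\phi$ in a smooth representation is \emph{harmonic at~$v$} if it is fixed by $I_v$ and
\[
\Tr_{v,j}\phi:=\sum_{h\in Q_{v,j}/I_v}h\phi=0\qquad\text{for }0\leq j\leq r-1.
\]
\end{definition}

In characteristic~0, this condition singles out the Iwahori-fixed vectors of the Steinberg representation. Since $\tilde I_v$ normalises $I_v$ and each $Q_{v,j}$, it preserves the space of harmonic vectors.

\begin{lemma}\label{lem:harmonic}
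Let $1\leq i\leq r-1$ and $z=\varpi_v^{\,i}\,t_{v,i}^{\,r}\in\SL_r(K_v)$. If $\phi$ is harmonic at~$v$, then for every $m\geq0$,
\[
\sum_{x\in\Mat(\cO_v)/\varpi_v^{rm}\Mat(\cO_v)}n(x)z^m\phi=\pm\phi .
\]
\end{lemma}

\begin{proof}
We have $z^mn(x)z^{-m}=n(\varpi_v^{rm}x)$. By the Iwahori factorisation of $I_v$ with respect to~$P$, the elements $n(x)z^m$ in the sum represent $I_vz^mI_v/I_v$. The operator attached to this double coset is a product of operators attached to the double cosets $I_vs_jI_v$, one for each letter in a reduced word for $z^m$ \cite[\textsection 3]{IM65}. Each of these equals $\Tr_{v,j}-1$ and sends $\phi$ to~$-\phi$.
\end{proof}

\subsection{Supports}\label{sec:supports}

To $g\in G(\bA)$ we attach the vector bundle $E_g$ on $C$ with generic fibre $K^r$ and completed stalks $g_w\cO_w^r$. This identifies $G(K)\backslash G(\bA)/\prod_wG(\cO_w)$ with the set of isomorphism classes of bundles of rank~$r$. For any bundle $\cL$ with generic fibre $\cL_K$ and completed stalks~$\cL_w$, we have
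\begin{equation}\label{eq:adelicH1}
H^1(C,\cL)=(\cL_K\otimes\bA)\Big/\Big(\cL_K+\prod_w\cL_w\Big).
\end{equation}
If $E'\subset E_g$ is the subbundle with generic fibre $V\subset K^r$, then $\cH=\mathcal{H}om(E_g/E',E')$ has generic fibre $\Hom(K^r/V,V)$. We view its elements as endomorphisms of~$K^r$. The lattice $\cH_w$ then consists of those elements of $\Hom(K^r/V,V)\otimes K_w$ which preserve $g_w\cO_w^r$.

Fix a finite set of places $R$ and a place $v\in R$, and put
\[
D=\deg R,\qquad \cU=\prod_w\cU_w=\prod_{w\in R}G_w(1)\times\prod_{w\notin R}G(\cO_w).
\]
Let $\cA_{R,v}\subset\cA$ be the subspace of functions which are fixed by $\cU$ and harmonic at~$v$. We write $\mu_{\max}$ and $\mu_{\min}$ for the largest and smallest Harder--Narasimhan slopes of a bundle.

\begin{proposition}\label{prop:support}
If $\phi\in\cA_{R,v}$ and $\phi(g)\neq0$, then
\[
\mu_{\max}(E_g)-\mu_{\min}(E_g)\leq(r-1)(2g_C-2+2D).
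\]
\end{proposition}

\begin{proof}
Suppose that the inequality fails. Then some non-zero proper step $E'$ of the Harder--Narasimhan filtration satisfies $\mu_{\min}(E')-\mu_{\max}(E_g/E')>2g_C-2+2D$. Let $V$ and $\cH$ be as above. Serre duality gives
\begin{equation}\label{eq:vanishing}
H^1(C,\cH(-R-v))^\vee=\Hom\big(E',(E_g/E')\otimes\Omega^1_C(R+v)\big)=0 .
\end{equation}

A chamber in the building of $\SL_r(K_v)$ is a chain of lattices $(L_j)_{j\in\mathbb Z}$ in $K_v^r$, taken up to shift, with $L_j\subsetneq L_{j+1}$ and $L_{j-r}=\varpi_vL_j$. Let $\sigma_0$ be the chamber with stabiliser~$I_v$, and define a function $c$ on chambers by $c(g_vh\sigma_0)=\phi(gh)$ for $h\in\SL_r(K_v)$. It has two properties:
\begin{enumerate}
\item the sum of $c$ over the $|v|+1$ chambers containing a given face of codimension~1 is zero;
\item $c$ is invariant under every $\gamma\in\SL_r(K)$ such that $g_w^{-1}\gamma g_w\in\cU_w$ for all $w\neq v$.
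\end{enumerate}

Write $g_v\sigma_0=(L_j)$ with $L_0=g_v\cO_v^r$. Put $V_v=V\otimes K_v$, and let $\bar L_j$ be the image of $L_j$ in $K_v^r/V_v$. Of any $r$ consecutive inclusions $\bar L_j\subseteq\bar L_{j+1}$, exactly $r-\dim V$ are strict. Hence there is a $j$ with $\bar L_{j-1}=\bar L_j\neq\bar L_{j+1}$. Choose $e\in(L_j\cap V_v)\setminus L_{j-1}$, and a linear form $\lambda$ on $K_v^r/V_v$ with $\lambda(L_{j+1})=\cO_v$ and $\lambda(L_j)\subseteq\varpi_v\cO_v$. Let $X$ be the endomorphism $y\mapsto\lambda(y)e$. For $j-r<m\leq j$ we have $XL_m\subseteq\varpi_vL_j\subset L_m$. By periodicity $X$ preserves every~$L_m$, and in particular $X\in\cH_v$.

Consider the face of $g_v\sigma_0$ obtained by omitting the homothety class of~$L_j$. The chambers containing it correspond to the lines in the plane $L_{j+1}/L_{j-1}$, with $g_v\sigma_0$ corresponding to the line spanned by~$e$. The elements $1+aX$ with $a\in\cO_v$ act on this plane as the transvections along~$e$, so they permute the other $|v|$ chambers transitively.

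Given $a\in\cO_v$, equations \eqref{eq:adelicH1} and~\eqref{eq:vanishing} provide $Y\in\Hom(K^r/V,V)$ such that
\[
Y\in\cH_w\ \ (w\notin R),\qquad Y\in\varpi_w\cH_w\ \ (w\in R\setminus\{v\}),\qquad Y-aX\in\varpi_v^2\cH_v .
\]
Then $\gamma=1+Y$ satisfies the hypothesis of property~2, and $\gamma=(1+aX)(1+Y-aX)$. The second factor fixes every lattice between $\varpi_v^2L_0$ and~$L_0$. Every lattice in one of our $|v|+1$ chambers is homothetic to such a lattice, so $\gamma$ acts on these chambers as $1+aX$ does. It follows that $c$ is constant on the $|v|$ chambers other than $g_v\sigma_0$. As $|v|=0$ in~$\bF$, property~1 gives $\phi(g)=c(g_v\sigma_0)=0$.
\end{proof}

\begin{corollary}\label{cor:finite}
For any place $w_0$, the functions in $\cA_{R,v}$ which are fixed by the scalar matrix $\varpi_{w_0}$ form a finite-dimensional space.
\end{corollary}

\begin{proof}
Up to twisting by powers of $\cO_C(w_0)$, only finitely many bundles of rank $r$ on $C$ satisfy the bound of Proposition~\ref{prop:support}. Each of them lies under finitely many elements of $G(K)\backslash G(\bA)/\cU$.
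\end{proof}

\section{Non-vanishing of Hecke eigenvalues}\label{sec:nonvanishing}

We now compare Lemmas~\ref{lem:unramified} and~\ref{lem:harmonic} on a single orbit of the unipotent radical of~$P$, on which an automorphic function becomes a function on a finite vector space. Each vanishing Hecke eigenvalue gives a subspace along which this function sums to zero. Harmonicity gives a subspace of bounded codimension on which it does not. We keep the notation $R$, $v$, $D$ and $\cU$ of \textsection\ref{sec:supports}.

\subsection{Counting vanishing eigenvalues}

\begin{lemma}\label{lem:CW}
Let $W$ be a finite-dimensional $\bF_p$-vector space, and let $H_1,\dots,H_s$ be subspaces whose sum is direct. Let $F\colon W\to\bF$ be a function which sums to zero on every coset of every~$H_j$. If $W'\subseteq W$ is a subspace with $\sum_{y\in W'}F(y)\neq0$, then $s\leq(p-1)\dim(W/W')$.
\end{lemma}

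\begin{proof}
Let $W'$ be cut out by linear forms $\ell_1,\dots,\ell_n$, where $n=\dim(W/W')$. Its indicator function is the polynomial $\prod_a(1-\ell_a^{p-1})$, of degree $(p-1)n$. Expand it in coordinates adapted to a decomposition $W=H_1\oplus\dots\oplus H_s\oplus H'$. If $s>(p-1)n$, then each monomial $M$ in the expansion omits all the coordinates of some~$H_j$. Thus $M$ is constant on the cosets of~$H_j$, and $\sum_{y\in W}M(y)F(y)=0$. Summing over the monomials gives $\sum_{y\in W'}F(y)=0$.
\end{proof}

\begin{proposition}\label{prop:count}
Let $0\neq\phi\in\cA_{R,v}$ and $1\leq i\leq r-1$. Then the number of places $w\notin R$ with $\T_{w,i}\phi=0$ is at most $2r^3(p-1)\log_p(q)(g_C+D)$.
\end{proposition}

\begin{proof}
Let $w_1,\dots,w_s$ be distinct such places. Choose $g$ with $\phi(g)\neq0$, and put $E=E_g$. We proceed in four steps.

1. We first move $g$ into a good position. Since $C$ has line bundles of every degree, there is a line bundle $\cM$ with
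\[
2g_C-2+\deg v<\mu_{\min}(E\otimes\cM)\leq2g_C-1+\deg v .
\]
By Proposition~\ref{prop:support}, $\deg(E\otimes\cM)\leq2r^2(g_C+D)$. Moreover $H^1(C,E\otimes\cM(-v))=0$, so global sections of $E\otimes\cM$ surject onto the fibre at~$v$. The first $r-i$ columns of $g_v$ span a subspace of the fibre of $E$ at~$v$. Lifting a basis of the corresponding subspace for $E\otimes\cM$ and saturating, we find a subbundle $E'\subset E$ of rank $r-i$ with this fibre at $v$ and with $\deg(E'\otimes\cM)\geq0$. Then $\cH=\mathcal{H}om(E/E',E')$ satisfies
\begin{equation}\label{eq:degH}
\deg\cH=r\deg(E'\otimes\cM)-(r-i)\deg(E\otimes\cM)\geq-2r^2(r-1)(g_C+D).
\end{equation}

After multiplying $g$ on the left by an element of $G(K)$, the generic fibre of $E'$ is the subspace stabilised by~$P$, and the generic fibre of $\cH$ is $\Mat(K)$. The choice of the fibre of $E'$ at $v$ means that $g_v\in P(K_v)G_v(1)$. Using also the Iwasawa decomposition, we may multiply $g$ on the right by an element of $\cU$ so that
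\[
g_w\in P(K_w)\qquad\text{for }w=v\text{ and for all }w\notin R .
\]
At these places, conjugation by $g_w$ induces a $K_w$-linear automorphism of $\Mat(K_w)$ which maps $\Mat(\cO_w)$ onto~$\cH_w$.

2. Put $\cL=\cH(-R+v)$, and choose $m\geq0$ so large that
\begin{equation}\label{eq:m}
H^0\big(C,\cL(2w_1+\dots+2w_s-rmv)\big)=0 .
\end{equation}
With $z$ as in Lemma~\ref{lem:harmonic}, define
\[
F(x)=\phi(n(x)gz^m),\qquad x\in\Mat(\bA).
\]
This function is invariant under translation by $\Mat(K)$. It is also invariant under $\varpi_v^{rm}\cL_v\times\prod_{w\neq v}\cL_w$, because $(gz^m)^{-1}n(x)gz^m\in\cU$ for $x$ in this group. By \eqref{eq:adelicH1}, $F$ is a function on the finite vector space $W=H^1(C,\cL(-rmv))$.

3. Evaluating the identity of Lemma~\ref{lem:harmonic} at~$g$, we obtain
\begin{equation}\label{eq:nonzero}
\sum_{y\in\cL_v/\varpi_v^{rm}\cL_v}F(y)=\pm\phi(g)\neq0 .
\end{equation}
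By \eqref{eq:m}, there is an exact sequence
\[
0\longrightarrow H^0(C,\cL)\longrightarrow\cL_v/\varpi_v^{rm}\cL_v\longrightarrow W\longrightarrow H^1(C,\cL)\longrightarrow0 .
\]
Let $W'$ be the kernel of $W\to H^1(C,\cL)$. The left-hand side of \eqref{eq:nonzero} equals $\#H^0(C,\cL)\cdot\sum_{y\in W'}F(y)$. As $\bF$ has characteristic~$p$, we conclude that $H^0(C,\cL)=0$ and that $\sum_{y\in W'}F(y)\neq0$. Riemann--Roch and \eqref{eq:degH} now give
\[
\dim_{\bF_q}(W/W')=i(r-i)(g_C-1+D-\deg v)-\deg\cH\leq2r^3(g_C+D).
\]

4. Let $H_j=\varpi_{w_j}^{-2}\cL_{w_j}/\cL_{w_j}$. By \eqref{eq:m}, the natural map $H_1\oplus\dots\oplus H_s\to W$ is injective. Evaluating the identity of Lemma~\ref{lem:unramified} for $w_j$ at the point $n(x)gz^m$ gives $\sum_{y\in H_j}F(x+y)=0$ for all~$x$. The bound on $s$ now follows from Lemma~\ref{lem:CW}.
\end{proof}

\subsection{The non-vanishing theorem}

It remains to remove the restriction on the level at~$R$ and to make the exceptional set uniform.

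\begin{theorem}\label{thm:nonvanishing}
Let $R$ be a finite set of places. There is a finite set of places $\Sigma\supseteq R$, depending only on $C$, $r$ and~$R$, such that the following holds. Let $\phi\in\cA$ be an eigenvector which is unramified outside $R$ and harmonic at some $v\in R$, with eigensystem $(\lambda_{w,i})$.
\begin{enumerate}
\item For each $i$, at most $2r^3(p-1)\log_p(q)(g_C+\deg R)$ places $w\notin R$ satisfy $\lambda_{w,i}=0$.
\item We have $\lambda_{w,i}\neq0$ for all $w\notin\Sigma$ and all~$i$.
\end{enumerate}
\end{theorem}

\begin{proof}
The translates of $\phi$ under $\prod_{w\in R}G_w(1)$ span a finite-dimensional space. All its non-zero elements are harmonic at $v$ and have the same eigensystem as~$\phi$. The group acts on this space through a finite $p$-group, so it fixes a non-zero vector. We may therefore assume that $\phi\in\cA_{R,v}$. Part~1 now follows from Proposition~\ref{prop:count} and the invertibility of~$\T_{w,r}$.

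For part~2, fix a place $w_0\notin R$. For $b\in\bF^\times$, the function $g\mapsto b^{\deg\det g}\phi(g)$ lies in $\cA_{R,v}$ and has eigenvalues $b^{-i\deg w}\lambda_{w,i}$. This twist does not change which eigenvalues vanish, so we may assume that $\lambda_{w_0,r}=1$. Then $\phi$ lies in the finite-dimensional space of Corollary~\ref{cor:finite}. Only finitely many eigensystems occur in these spaces as $v$ runs through~$R$, and by part~1 each of them has only finitely many vanishing eigenvalues.
\end{proof}

\section{Applications to Drinfeld modular forms}\label{sec:dmf}

After recalling the definitions, we show that a Drinfeld cusp form has a non-zero reduction in~$\cA$. Theorem~\ref{thm:nonvanishing} then gives the purity of newforms, and a dimension count shows that they account for most eigensystems.

\subsection{Background}

We follow Basson, Breuer and Pink \cite{BBP24}, but use homogeneous coordinates. Let $\tilde\Omega^r\subset\Cinf^r$ be the set of column vectors whose entries are linearly independent over~$K_\infty$. The group $G(K_\infty)$ acts on it by matrix multiplication. The Drinfeld period domain $\Omega^r$ is the subset where the last entry is~1. A modular form of weight $k$ on $\Omega^r$ extends uniquely to a function $F$ on $\tilde\Omega^r$ with $F(c\omega)=c^{-k}F(\omega)$, and we identify the two. In type~$l$, the transformation law under a congruence subgroup $\Gamma$ becomes $F(\gamma\omega)=\det(\gamma)^{-l}F(\omega)$.

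A holomorphic function satisfying this law is a modular form (resp.\ a cusp form) if, for every $\delta\in G(K)$, its translate by $\delta$ has a $u$-expansion of order $\geq0$ (resp.\ $\geq1$). The coefficients of this expansion are holomorphic functions on $\Omega^{r-1}$, and it suffices to test finitely many~$\delta$ \cite[\textsection\textsection 5--6]{BBP24}.

\begin{definition}\label{def:dmf}
Let $k\geq1$ and $l\in\mathbb Z$, and let $\cK\subset G(\bA_\fin)$ be a compact open subgroup. A \emph{Drinfeld cusp form of rank~$r$, weight~$k$, type~$l$, and level~$\cK$} is a function $f\colon\tilde\Omega^r\times G(\bA_\fin)/\cK\to\Cinf$ such that:
\begin{enumerate}
\item $f(\gamma\omega,\gamma g)=\det(\gamma)^{-l}f(\omega,g)$ for all $\gamma\in G(K)$;
\item for every $g$, the function $f(-,g)$ is a cusp form of weight $k$ and type $l$ for $\Gamma_g=G(K)\cap g\cK g^{-1}$.
\end{enumerate}
These functions form a space $\S_{k,l}(\cK)$. The union of these spaces over all $\cK$ is a smooth representation of $G(\bA_\fin)$ under right translation, whose eigenvectors we call \emph{eigenforms}. We say that $f$ is \emph{new at} a prime $\fq$ if it is harmonic at~$\fq$.
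\end{definition}

The space $\S_{k,l}(\cK)$ is the direct sum of the spaces $\S_{k,l}(\Gamma_g)$, where $g$ runs over the finite set $G(K)\backslash G(\bA_\fin)/\cK$. It is finite-dimensional \cite[\textsection 11]{BBP24}.

\begin{remark}
Let $r=2$ and $A=\bF_q[T]$, and let $\wp$ be the monic generator of~$\fp$. In level~1, the operator $\T_{\fp,1}$ sends $F(z)=f((z,1)^t,1)$ to
\[
\wp^{l-k}\Big(\wp^kF(\wp z)+\sum_{\deg b<\deg\wp}F\Big(\frac{z+b}{\wp}\Big)\Big).
\]
So $\T_{\fp,1}$ is normalised like the operator $\T_\fp$ of \cite{dV24a}, and is $\wp^{l-k}$ times the operator of \cite{Gek88}. In level $\Gamma_0(\fq)$, the kernels of the two maps $\Tr_{\fq,j}$ are the kernels of the trace and the twisted trace, whose intersection is the space of newforms of \cite{BV19}.
\end{remark}

We will use the Satake compactification in the following form \cite[\textsection\textsection 4--5]{Pin13}, \cite[\textsection\textsection 9--11]{BBP24}. Suppose that $\cK\subset G(\hat A)$ is \emph{fine}, meaning that its image in $G(\bF_\fq)$ is unipotent for some~$\fq$. Then the modular forms of weight $k$ and level $\cK$ are the sections of the $k$-th power of an ample line bundle on a projective variety of dimension $r-1$. An inclusion $\cK'\subset\cK$ induces a finite morphism of degree $[\cK:\cK']$ which is compatible with the line bundles. The universal Drinfeld module extends over the boundary, where its rank lies between $1$ and $r-1$.

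Fix a non-constant $a\in A$. For $\omega\in\tilde\Omega^r$, let $\Lambda_\omega=A\omega_1+\dots+A\omega_r$, with exponential function $e_\omega(X)=X\prod_{0\neq\lambda\in\Lambda_\omega}(1-X/\lambda)$. In the associated Drinfeld module, $a$ acts by
\begin{equation}\label{eq:drinfeld}
aX\prod_{0\neq\mu\in a^{-1}\Lambda_\omega/\Lambda_\omega}\Big(1-\frac X{e_\omega(\mu)}\Big)=aX+b_1(\omega)X^q+\dots+b_d(\omega)X^{q^d}.
\end{equation}
The $b_j$ are modular forms for $G(A)$, and $\Delta=b_d$ is a cusp form without zeros on~$\tilde\Omega^r$. Let $\Gamma(\fn)\subset G(A)$ be the principal congruence subgroup of a non-zero proper ideal~$\fn$. Since the rank of the extended Drinfeld module is everywhere positive, the $b_j$ have no common zero on the compactification of $\Gamma(\fn)\backslash\Omega^r$. Consequently, \emph{every modular form for $\Gamma(\fn)$ is integral over $\Cinf[b_1,\dots,b_d]$}.

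\subsection{Reduction at infinity}

Let $m(\omega)$ be the smallest absolute value of a non-zero element of~$\Lambda_\omega$. Let $\rho(\omega)\geq m(\omega)$ be the smallest number such that $\Lambda_\omega$ contains $r$ elements of absolute value $\leq\rho(\omega)$ which are linearly independent over~$K$. In this subsection, the constants implied by $\ll$ and $\gg$ do not depend on~$\omega$.

\begin{lemma}\label{lem:decay}
Let $F$ be a cusp form of weight $k$ for $\Gamma(\fn)$. Then for every $M\geq0$,
\[
|F(\omega)|\ll m(\omega)^{-k}\,\big(m(\omega)/\rho(\omega)\big)^M .
\]
\end{lemma}

\begin{proof}
By homogeneity, we may assume that $m(\omega)=1$. In \eqref{eq:drinfeld}, choose each $\mu$ of minimal absolute value in its class. Then $|\mu|\geq|a|^{-1}$ and
\begin{equation}\label{eq:exp}
|e_\omega(\mu)|=|\mu|\prod_{0\neq\lambda\in\Lambda_\omega}\max(1,|\mu/\lambda|)\geq|a|^{-1}.
\end{equation}
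Hence the $b_j(\omega)$ are bounded. By integrality, every modular form for $\Gamma(\fn)$ is bounded on the set where $m(\omega)=1$.

The elements $a\mu$ represent all non-zero classes of $\Lambda_\omega/a\Lambda_\omega$, so they span a submodule of rank~$r$. Thus $|\mu|\geq\rho(\omega)/|a|$ for at least one~$\mu$. Let $\lambda_0\in\Lambda_\omega$ have absolute value~1, and let $N\geq1$. In the product \eqref{eq:exp} for this~$\mu$, keep only the factors with $\lambda=c\lambda_0$, where $c$ runs through a fixed set of $N$ non-zero elements of~$A$. This gives $|e_\omega(\mu)|\gg\rho(\omega)^N$, and therefore
\[
|\Delta(\omega)|=|a|\prod_\mu|e_\omega(\mu)|^{-1}\ll\rho(\omega)^{-N}\qquad\text{for every }N.
\]

It now suffices to show that $F^n/\Delta$ is a modular form for some $n\geq1$. This function is holomorphic and satisfies the transformation law. Take $n$ at least as large as the order of the $u$-expansion of $\Delta$ at each of the finitely many $\delta$ that have to be tested. For such a~$\delta$, the coefficients of negative index in the expansion of $F^n/\Delta$ vanish at every point of $\Omega^{r-1}$ where the leading coefficient of $\Delta$ is non-zero. The holomorphic functions on $\Omega^{r-1}$ form an integral domain, so these coefficients vanish identically.
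\end{proof}

\begin{construction}\label{constr:lift}
Fix $\xi\in\Cinf$ with $|\xi|=q^{\,l-k/r}$. For $f\in\S_{k,l}(\cK)$ and $\omega_0\in\tilde\Omega^r$, define a function on $G(\bA)=G(K_\infty)\times G(\bA_\fin)$ by
\[
\Phi_f(g)=\xi^{\deg\det g}\,\det(g_\infty)^l\,f(g_\infty\omega_0,g_\fin).
\]
It is continuous, left invariant under $G(K)$, and right invariant under~$\cK$. A scalar $c\in K_\infty^\times$ multiplies it by $\xi^{r\deg c}c^{rl-k}$, which has absolute value~1. For $h\in G(\bA_\fin)$, we have
\begin{equation}\label{eq:equivariance}
h\Phi_f=\xi^{\deg\det h}\,\Phi_{hf}.
\end{equation}
\end{construction}

\begin{lemma}\label{lem:compact}
For every $\varepsilon>0$, there is a compact set $X\subset G(\bA)$ such that $|\Phi_f|<\varepsilon$ outside $G(K)K_\infty^\times X$.
\end{lemma}

\begin{proof}
Since $G(K)\backslash G(\bA_\fin)/\cK$ is finite, we may fix~$g_\fin$. Choose $\fn$ with $\Gamma(\fn)\subseteq\Gamma_{g_\fin}$, and put $F=f(-,g_\fin)$ and $\omega=g_\infty\omega_0$. Then $|\Phi_f(g)|$ is a constant multiple of $|\det g_\infty|^{k/r}|F(\omega)|$.

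The function $y\mapsto|y\omega_0|$ is a norm on the row vectors in $K_\infty^r$, and $m(\omega)$ is the length of a shortest non-zero vector in the lattice $A^rg_\infty$. By definition of~$\rho$, there is a matrix $x$ with entries in $A$ and $\det x\neq0$ such that the rows of $xg_\infty$ have length at most $\rho(\omega)$. Hence $|\det g_\infty|\leq|\det(xg_\infty)|\ll\rho(\omega)^r$. Lemma~\ref{lem:decay} with $M=k+1$ gives
\[
|\Phi_f(g)|\ll\frac{m(\omega)}{\rho(\omega)}\ll\frac{m(\omega)}{|\det g_\infty|^{1/r}} .
\]
By Mahler's compactness criterion, any set on which the right-hand side is bounded away from zero is relatively compact in $\Gamma(\fn)K_\infty^\times\backslash G(K_\infty)$.
\end{proof}

From now on, $R$ is a finite set of places containing~$\infty$.

\begin{proposition}\label{prop:reduction}
Let $f$ be an eigenform of weight $k$ and type $l$ which is unramified outside~$R$, with eigensystem $(\alpha_{\fp,i})$. Then $|\alpha_{\fp,i}|\leq|\fp|^{i(l-k/r)}$ for all $\fp\notin R$ and all~$i$. Moreover, there is an eigenvector $\phi\in\cA$, unramified outside~$R$, whose eigenvalues are the images in $\bF$ of the elements $\xi^{-i\deg\fp}\alpha_{\fp,i}$. If $f$ is new at~$\fq$, then $\phi$ is harmonic at~$\fq$.
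\end{proposition}

\begin{proof}
Choose $\omega_0$ such that $\Phi_f\neq0$. By Lemma~\ref{lem:compact}, the function $|\Phi_f|$ attains a maximum, and after scaling $f$ this maximum is~1. Equation~\eqref{eq:equivariance} gives
\[
\T_{\fp,i}\Phi_f=\xi^{-i\deg\fp}\alpha_{\fp,i}\,\Phi_f .
\]
The left-hand side is a sum of translates of~$\Phi_f$. By the ultrametric inequality, $|\xi^{-i\deg\fp}\alpha_{\fp,i}|\leq1$, which is the first claim.

Let $\phi\colon G(K)\backslash G(\bA)\to\bF$ be the reduction of~$\Phi_f$. It is non-zero and locally constant, and $K_\infty^\times$ acts on it by a character. By Lemma~\ref{lem:compact}, it is supported in $G(K)K_\infty^\times X$ for a compact set~$X$. By compactness, there is an open subgroup $\cU'$ with $\phi(xu)=\phi(x)$ for all $x\in X$ and $u\in\cU'$. The same then holds for all $x$ in the support of~$\phi$. In particular, the support is stable under $\cU'$, and $\phi$ is fixed by~$\cU'$. So $\phi\in\cA$. The remaining claims follow by reduction from \eqref{eq:equivariance}, as $\deg\det h=0$ for $h\in G(\cO_\fp)$ and for $h\in\SL_r(K_\fq)$.
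\end{proof}

\subsection{Purity of newforms}

\begin{theorem}[Purity]\label{thm:purity}
Let $\Sigma\supseteq R$ be the finite set of Theorem~\ref{thm:nonvanishing}. Let $f$ be an eigenform of any weight $k$ and type $l$ which is unramified outside $R$ and new at some prime~$\fq$. Then its eigenvalues satisfy
\begin{equation}\label{eq:pure}
|\alpha_{\fp,i}|_\infty=|\fp|^{\,i(l-k/r)}\qquad\text{for all }\fp\notin\Sigma\text{ and }1\leq i\leq r .
\end{equation}
For each $i$, the equality fails for at most $2r^3(p-1)\log_p(q)(g_C+\deg R)$ primes $\fp\notin R$.
\end{theorem}

\begin{proof}
We have $\fq\in R$: otherwise $f$ would be fixed by some $Q_{\fq,j}$, and $\Tr_{\fq,j}f=(|\fq|+1)f=f$ would not vanish. Let $\phi$ be the eigenvector of Proposition~\ref{prop:reduction}, with eigensystem $(\lambda_{\fp,i})$. The equality $|\alpha_{\fp,i}|_\infty=|\fp|^{i(l-k/r)}$ holds if and only if $\lambda_{\fp,i}\neq0$. Since $\phi$ is harmonic at~$\fq$, both claims follow from Theorem~\ref{thm:nonvanishing}.
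\end{proof}

\begin{remark}
No semisimplicity is needed to apply the theorem. The forms of a given level which are new at $\fq$ make up a finite-dimensional space on which the Hecke operators commute, so each eigenvalue of $\T_{\fp,i}$ on this space belongs to an eigenform. Thus for $\fp\notin\Sigma$, the $\infty$-adic Newton polygon of $\T_{\fp,i}$ on this space is a straight line, in all weights at once.
\end{remark}

\begin{remark}\label{rmk:exceptional}
In general one cannot take $\Sigma=R$. An elliptic curve over $K$ with split multiplicative reduction at $\infty$ and multiplicative reduction at $\fq$ gives rise to an eigenform of rank~2, weight~2, and type~1 which is new at~$\fq$. Its eigenvalues are the traces of Frobenius modulo~$p$ \cite{GR96}, so they vanish at the primes of supersingular reduction.
\end{remark}

\subsection{The proportion of pure forms}

Fix $k$ and~$l$. The space of all cusp forms of weight $k$ and type $l$ which are unramified outside $R$ is the direct sum of its generalised Hecke eigenspaces. Let $B$ be the sum of those whose eigensystem does not satisfy \eqref{eq:pure}. It is stable under $G(K_\fq)$ for every prime $\fq\in R$. Our aim is to bound the dimension of $B^\cK=B\cap\S_{k,l}(\cK)$.

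Let $\fq\in R$ be a prime, and let $J_\fq$ be either $\tilde I_\fq$ or its pro-$p$ Sylow subgroup. Then $J_\fq$ is normal in $J_\fq I_\fq$. The index $n_\fq$ is $1$ in the first case and $(|\fq|-1)^{r-1}$ in the second, so it is prime to~$p$. Averaging therefore defines an idempotent $e_\fq$ on the $J_\fq$-fixed vectors, whose image consists of the $J_\fq I_\fq$-fixed vectors. Each $J_\fq Q_{\fq,j}$ is a compact open subgroup of $G(K_\fq)$ which contains $J_\fq I_\fq$ with index $|\fq|+1$.

\begin{lemma}\label{lem:injective}
The following map is injective:
\[
B^{J_\fq}\longrightarrow(1-e_\fq)B^{J_\fq}\oplus\bigoplus_{j=0}^{r-1}B^{J_\fq Q_{\fq,j}},\qquad f\longmapsto\big((1-e_\fq)f,\,(\Tr_{\fq,j}e_\fq f)_j\big).
\]
It commutes with the Hecke operators and with $G(K_{\fq'})$ for every other prime $\fq'\in R$.
\end{lemma}

\begin{proof}
The second claim is clear. The kernel consists of forms which are new at~$\fq$, and it is a union of finite-dimensional Hecke-stable subspaces. If it were non-zero, it would contain an eigenform, which would satisfy \eqref{eq:pure} by Theorem~\ref{thm:purity}. This contradicts the definition of~$B$.
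\end{proof}

\begin{corollary}\label{cor:squarefree}
Let $r=2$, let $\fn$ be a product of $s$ distinct primes, and let $\cK_0(\fn)\subset G(\hat A)$ be the group of matrices which are upper triangular modulo~$\fn$. Then every eigensystem on $\S_{k,l}(\cK_0(\fn))$ which is not pure occurs in level~1. The total multiplicity of these eigensystems is at most $2^s\dim\S_{k,l}(G(\hat A))$.
\end{corollary}

\begin{proof}
Let $R$ consist of $\infty$ and the primes dividing~$\fn$. Apply Lemma~\ref{lem:injective} with $J_\fq=\tilde I_\fq$ at each of these primes in turn. Here $e_\fq=1$, and both groups $J_\fq Q_{\fq,j}$ are conjugate to $G(\cO_\fq)$. So $B^{\cK_0(\fn)}$ embeds Hecke-equivariantly into $2^s$ copies of $\S_{k,l}(G(\hat A))$.
\end{proof}

To pass from dimensions to proportions, we need to know how the dimension grows with the level.

\begin{lemma}\label{lem:dimension}
Let $\cK'\subset\cK$ be compact open subgroups of $G(\bA_\fin)$, and suppose that the image of $\cK$ in $G(K_{\fq_0})$ is a pro-$p$ group for some prime~$\fq_0$. Then
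\[
\frac{\dim\S_{k,l}(\cK')}{\dim\S_{k,l}(\cK)}=[\cK:\cK']+o(1)\qquad\text{as }k\to\infty .
\]
If $r=2$, the error term is zero for all $k\geq2$.
\end{lemma}

\begin{proof}
After conjugation, $\cK$ is a fine subgroup of $G(\hat A)$. The groups $\Gamma_g$ lie in $\SL_r(K)$, so the dimensions do not depend on~$l$. For the spaces of all modular forms, the asymptotic statement follows by comparing the leading coefficients of the Hilbert polynomials of the two Satake compactifications. On each component, multiplication by a fixed non-zero cusp form, of weight $k_0$ say, embeds the modular forms of weight $k-k_0$ into the cusp forms of weight~$k$. Hence the cusp forms have the same asymptotic dimension.

Let $r=2$ and $k\geq2$. The groups $\Gamma_g$ have no non-trivial torsion of order prime to~$p$. For such groups, $\dim\S_{k,l}(\Gamma)=(k-1)|\chi(\Gamma)|$, where $\chi(\Gamma)\neq0$ is the Euler--Poincar\'e characteristic; see \cite{Tei91}, \cite[\textsection 5]{Boc02} and \cite[II.2.9]{Ser80}. Passing to a subgroup multiplies $\chi$ by the index. For each~$g$, the indices in $\Gamma_g$ of the groups attached to the components of level $\cK'$ above $g$ add up to $[\cK:\cK']$. This gives the exact formula.
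\end{proof}

\begin{theorem}\label{thm:density}
Let $\cK=\prod_\fq\cK_\fq\subset G(\hat A)$ be an open subgroup with $\cK_\fq=G(\cO_\fq)$ for $\fq\notin R$, and suppose that $\cK_{\fq_0}$ is a pro-$p$ group. Let $R_0$ be the set of primes with $\cK_\fq=\tilde I_\fq$, and let $R_1$ be the set of primes $\fq\neq\fq_0$ for which $\cK_\fq$ is a pro-$p$ group. Then, as $k\to\infty$,
\[
\frac{\dim B^\cK}{\dim\S_{k,l}(\cK)}\leq\prod_{\fq\in R_0}\frac r{|\fq|+1}\ \prod_{\fq\in R_1}\Big(1-\frac{|\fq|+1-r}{(|\fq|+1)(|\fq|-1)^{r-1}}\Big)+o(1).
\]
If $r=2$, the inequality holds without the error term for all $k\geq2$.
\end{theorem}

\begin{proof}
Let $J_\fq=\tilde I_\fq$ for $\fq\in R_0$, and let $J_\fq$ be the pro-$p$ Sylow subgroup of $\tilde I_\fq$ for $\fq\in R_1$. After conjugation, we may assume that $\cK_\fq\subseteq J_\fq$ for $\fq\in R_1$. Let $\cK^+$ be obtained from $\cK$ by enlarging these components to~$J_\fq$. There is a chain of subgroups from $\cK$ to $\cK^+$, each normal of index $p$ in the next. If a group of order $p$ with generator $\sigma$ acts on a vector space $V$ in characteristic~$p$, then $(\sigma-1)^p=0$, and so $\dim V\leq p\dim V^\sigma$. Hence
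\[
\dim B^\cK\leq[\cK^+:\cK]\dim B^{\cK^+}.
\]
By Lemma~\ref{lem:dimension}, we may therefore assume that $\cK=\cK^+$.

For a function $\eta\colon R_0\cup R_1\to\{*,0,\dots,r-1\}$, let $\cK_\eta$ be obtained from $\cK$ by replacing $J_\fq$ with $J_\fq Q_{\fq,\eta(\fq)}$ whenever $\eta(\fq)\neq*$. Put
\[
V_\eta=\Big(\prod_{\eta(\fq)=*}(1-e_\fq)\Big)\S_{k,l}(\cK_\eta).
\]
Applying Lemma~\ref{lem:injective} at each prime of $R_0\cup R_1$ in turn embeds $B^\cK$ into $\bigoplus_\eta V_\eta$. The $e_\fq$ are commuting idempotents, so inclusion--exclusion gives
\[
\dim V_\eta=\sum_{Y\subseteq\eta^{-1}(*)}(-1)^{\#Y}\dim\S_{k,l}\Big(\cK_\eta\prod_{\fq\in Y}I_\fq\Big).
\]
All the levels in this sum have the component $\cK_{\fq_0}$ at~$\fq_0$. By Lemma~\ref{lem:dimension},
\[
\frac{\dim V_\eta}{\dim\S_{k,l}(\cK)}=\prod_{\eta(\fq)=*}\Big(1-\frac1{n_\fq}\Big)\prod_{\eta(\fq)\neq*}\frac1{n_\fq(|\fq|+1)}+o(1),
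\]
without error term if $r=2$ and $k\geq2$. The sum of the main terms over all $\eta$ is
\[
\prod_{\fq\in R_0\cup R_1}\Big(1-\frac1{n_\fq}+\frac r{n_\fq(|\fq|+1)}\Big),
\]
which is the product in the statement.
\end{proof}

In any rank, the theorem shows that Iwahori level at a single large prime makes most eigensystems of large weight pure. In rank~2, the factors at the primes in $R_1$ already suffice.

\begin{corollary}\label{cor:density}
Let $r=2$, and let $\cK(\fn)\subset G(\hat A)$ be the principal congruence subgroup of a non-zero proper ideal~$\fn$. For all $k\geq2$ and $l\in\mathbb Z$, the eigensystems on $\S_{k,l}(\cK(\fn))$ which are not pure have total multiplicity at most
\[
\frac32\prod_{\fq\mid\fn}\Big(1+\frac1{|\fq|}\Big)^{-1}\cdot\dim\S_{k,l}(\cK(\fn)).
\]
In particular, for every $\varepsilon>0$ there is an ideal $\fn_0$ such that their proportion is less than $\varepsilon$ for all $\fn$ divisible by $\fn_0$, all $k\geq2$, and all~$l$.
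\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:density} with any prime $\fq_0\mid\fn$. Each other prime $\fq\mid\fn$ contributes the factor $(1+1/|\fq|)^{-1}$, and $1+1/|\fq_0|\leq3/2$. The last claim follows because $\sum_\fq1/|\fq|$ diverges.
\end{proof}

\end{document}
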